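# Unitary Drinfeld twists and the existence of quantum Poincaré groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drinfeld quantized every triangular classical $r$-matrix by a formal twist. We prove an operator-algebraic version of his theorem. On any Lie group, a triangular $r$-matrix with unimodular support is quantized by unitary twists that are asymptotic to a formal twist to all orders. The same holds for non-unimodular supports under an orbit condition. Some condition is necessary, since we show that the connected $ax+b$ group has no nontrivial unitary twist. As an application, every triangular Poisson structure on the proper Poincaré group, outside one explicit family, is quantized by locally compact quantum groups. These act on quantum Minkowski spaces that have an invariant integral and a self-adjoint Klein–Gordon operator.

## 1. Introduction

Podleś [P] studied wave equations on those quantum Minkowski spaces of [PW] that carry a four-dimensional covariant differential calculus. His treatment is algebraic. The invariant measure is assumed, the hermiticity of the wave operator is heuristic, and the solutions are formal power series. He points out that proofs would need "the existence of topological structures" on the quantum Poincaré group and its Minkowski space.

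The classical counterparts of these quantum groups are the triangular $r$-matrices on the Poincaré algebra [Z]. Drinfeld [Dr] quantized every triangular $r$-matrix by a formal series. The existence problem is therefore a case of a general question: does Drinfeld's theorem hold with unitary operators in place of formal series?

### Definitions

All Lie groups are second countable. Let $\lambda$ be the left regular representation of $G$, let $W^*(G)=\lambda(G)''$, and let $\Delta(\lambda_g)=\lambda_g\otimes\lambda_g$. A *twist*, or dual unitary 2-cocycle, is a unitary $\Omega\in W^*(G)\bar\otimes W^*(G)$ with

$$(\Omega\otimes1)(\Delta\otimes\mathrm{id})(\Omega)=(1\otimes\Omega)(\mathrm{id}\otimes\Delta)(\Omega).\tag{1}$$

De Commer [DC] proved that $(W^*(G),\Omega\Delta(\cdot)\Omega^*)$ is then a locally compact quantum group. We write $G_\Omega$ for its dual.

Let $r\in\Lambda^2\mathfrak g$ be *triangular*, that is, $[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0$.

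**Definition.** A *unitary quantization* of $r$ on $G$ is a family of twists $(\Omega_\hbar)_{0<\hbar\le1}$ with the following property. There is a formal solution $\sum_k\hbar^k\Omega^{(k)}\in U(\mathfrak g_{\mathbb C})^{\otimes2}[[\hbar]]$ of (1), with $\Omega^{(0)}=1$ and $\Omega^{(1)}_{21}-\Omega^{(1)}=ir$, such that

$$\Big\|\Omega_\hbar v-\sum_{k<n}\hbar^k\Omega^{(k)}v\Big\|_2=O(\hbar^n)\qquad\text{for all } n \text{ and all } v\in C_c^\infty(G\times G).$$

The *support* of $r$ is the smallest subspace $\mathfrak f$ with $r\in\Lambda^2\mathfrak f$. It is a subalgebra. Write $r=\sum r^{jk}X_j\otimes X_k$ in a basis of $\mathfrak f$. The inverse matrix $(\omega_{jk})$ defines a nondegenerate 2-cocycle $\omega$ on $\mathfrak f$ [Dr].

Let $\tilde{\mathfrak f}=\mathfrak f\oplus\mathbb RZ$ be the central extension with bracket $[X,Y]+\omega(X,Y)Z$. Put $\mathcal A=\{\xi\in\tilde{\mathfrak f}^*:\xi(Z)=1\}$, and let $\ell\in\mathcal A$ be the functional that vanishes on $\mathfrak f$.

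**Definition.** A Lie group $F$ with Lie algebra $\mathfrak f$ is *admissible* if $\tilde{\mathfrak f}$ integrates to a central extension $1\to\mathbb R\to\tilde F\to F\to1$ for which the coadjoint orbit map $F\to\mathcal A$, $g\mapsto g\ell$, is injective with conull image.

### Previous results

Unitary twists were known for particular classes of groups.

- Rieffel [R] and Enock–Vainerman [EV] treated abelian supports.
- Stachura [S1] treated the disconnected $ax+b$ group. He also constructed the non-triangular $\kappa$-Poincaré group on the C\*-level [S2].
- Bieliavsky, Gayral, Neshveyev and Tuset constructed twists on abelian extensions with an essentially bijective 1-cocycle [B1, B2], and on a class of semidirect products modelled on $\mathrm{GL}_n\ltimes\mathbb R^n$ [B3]. They describe a more general setting as still in development [B4].
- The same authors showed abstractly that a twist exists when $W^*(G)$ is a type I factor [B1]. That argument gives no classical limit, and they left open its analogue for twisted group algebras.
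- For Kählerian groups such as the connected $ax+b$ group, the cocycle of [BG] turned out to be only coisometric. The connected $ax+b$ case is posed as an open problem in [B1].

### New results

**Theorem A.** Let $G$ be a Lie group and $r\in\Lambda^2\mathfrak g$ triangular, with support $\mathfrak f$. Then $r$ has a unitary quantization on $G$ in each of the following cases:

1. $\mathfrak f$ is unimodular;
2. $\mathfrak f$ is the Lie algebra of an admissible closed subgroup of $G$.

No polarization, Lagrangian ideal or factorization of the group is assumed. Case 1 covers, for example, every triangular $r$-matrix on every nilpotent Lie group.

Case 2 covers $\omega=\xi([\cdot,\cdot])$ on any real algebraic group $\mathbf F(\mathbb R)$ such that $\xi\in\mathfrak f^*$ has trivial stabilizer in $\mathbf F(\mathbb C)$. Indeed, the complex orbit is then Zariski open, and $g\xi$ is real only if $g=\bar g$.

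**Theorem B.** Let $r$ be a triangular $r$-matrix on the Poincaré algebra. Then $r$ has a unitary quantization on $SO(1,3)\ltimes\mathbb R^4$, except possibly when its support is conjugate to a Borel subalgebra of the Lorentz algebra and $\omega$ is not a coboundary. If the support is unimodular, $r$ also has a unitary quantization on $SL(2,\mathbb C)\ltimes\mathbb R^4$.

Here $SO(1,3)$ has two components. In Zakrzewski's table of 21 normal forms [Z], the exception is no. 5 with $\gamma\ne0$. The null-plane $\kappa$-Poincaré structure is among those covered.

**Theorem C.** Let $\Omega$ be a twist on either of these Poincaré groups $G$. There is a von Neumann algebra $\mathcal M_\Omega$, equal to $L^\infty(\mathbb R^4)$ when $\Omega=1$, with the following properties.

1. $G_\Omega$ acts ergodically on $\mathcal M_\Omega$ and preserves a normal semifinite faithful weight $\mu$.
2. The d'Alembertian defines an invariant self-adjoint operator on $L^2(\mathcal M_\Omega,\mu)$.
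3. Every nonzero bounded classical solution of the Klein–Gordon equation yields a nonzero solution in $\mathcal M_\Omega$.

**Theorem D.** Every twist on the connected $ax+b$ group is a coboundary $(u\otimes u)\Delta(u)^*$. In particular, no $r\neq0$ has a unitary quantization on this group.

**What is not proved.** The exceptional family in Theorem B remains open. Our quantum groups are identified by their classical limits; we do not realize the polynomial generators of [PW] as affiliated operators. We do not treat the quantum groups of [PW] that are not deformations of the classical group. Continuity in $\hbar$ away from $0$ is not claimed.

**Method.** Producing twists from irreducible projective representations goes back to Wassermann, Movshev and Etingof–Gelaki, and in the analytic setting to [DC, B1]. Section 2 uses the Mackey induction familiar from Duflo's work [Du]. Section 3 solves the multiplicity problem that this approach leaves. The main new step is in Section 4. There we correct a Berezin–Toeplitz operator to a unitary, and obtain its expansion from a localization estimate that uses only the freeness of the open orbit.

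We use standard facts on von Neumann algebras from [T]. We also use the following facts from [DC] and [B1, §2]. Put $(\hat Wf)(g,h)=f(hg,h)$. For a twist $\Omega$, let $N_\Omega\subset B(L^2G)$ be generated by the first-leg slices of $\hat W\Omega^*$. The right regular representation $V$ gives an action $\beta_g=\operatorname{Ad}V_g$ on $N_\Omega$.

- **(G1)** The action $\beta$ is ergodic and integrable, and $N_\Omega\rtimes G$ is a type I factor. The functions $g\mapsto\beta_g(x)\kappa$, with $x^*x$ integrable and $\kappa\in L^2G$, are total in $L^2(G;L^2G)$.
- **(G2)** $N_\Omega\cong L^\infty(G)$ equivariantly if and only if $\Omega$ is a coboundary.
- **(G3)** $G_\Omega$ has an ergodic action $\gamma$ on $N_\Omega$ that commutes with $\beta$.

## 2. The twisted regular representation

For $\xi\in\mathcal A$, let $\operatorname{Pf}(\xi)$ be the Pfaffian of the matrix $\xi([X_j,X_k])$, with brackets taken in $\tilde{\mathfrak f}$. It satisfies

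$$\operatorname{Pf}(g\xi)=\det(\operatorname{Ad}_g)^{-1}\operatorname{Pf}(\xi),\qquad\operatorname{Pf}(\ell)\ne0 .$$

An orbit is open exactly when $\operatorname{Pf}\ne0$ on it. So the components of $\{\operatorname{Pf}\neq0\}$ are the open orbits of the identity component, and the corresponding orbit maps are coverings. There are finitely many such components. Hence an admissible group has finitely many components.

**Lemma 1** (cf. [LM]). If $\mathfrak f$ is unimodular, the simply connected group $F$ is admissible.

*Proof.* Take $\tilde F$ simply connected. The polynomial $\operatorname{Pf}$ is constant on the open orbit $F\ell$, so it is a nonzero constant. Thus $F\to\mathcal A$ is a covering of an affine space, and is bijective. ∎

To prove Theorem A we may therefore make the following assumption.

> $F$ is admissible, $\iota:F\to G$ is a homomorphism inducing the inclusion $\mathfrak f\subset\mathfrak g$, and either $F$ is unimodular or $\iota$ is a closed embedding.

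**Proposition 2.** Let $E$ be a Lie group and $C$ a central circle with a faithful character $\chi$. Let $\ell\in\mathfrak e^*$ satisfy $\chi(\exp Y)=e^{i\ell(Y)}$ for $Y\in\mathfrak c$. Suppose that the stabilizer of $\ell$ is $C$ and that $E\ell$ is conull in $\ell+\mathfrak c^\perp$. Then $\operatorname{Ind}_C^E\chi$ is a multiple of an irreducible representation.

*Proof.* We use induction on $\dim E$. If $\dim E=1$, then $E=C$. So assume $\dim E>1$. The orbit $E\ell$ has positive measure, hence is open.

Let $\mathfrak a\supset\mathfrak c$ be any $E$-invariant ideal, and let $E_1$ be the stabilizer of $\ell|_{\mathfrak a}$. We claim:

(∗) The orbit of $\ell|_{\mathfrak a}$ is conull among the functionals on $\mathfrak a$ that extend $\ell|_{\mathfrak c}$, and $E_1\ell$ is conull in $\ell+\mathfrak a^\perp$.

By Fubini's theorem, almost every fibre of the restriction map to $\mathfrak a$ meets $E\ell$ in a conull set. The group $E$ permutes the fibres that meet $E\ell$ transitively, by affine maps. This proves (∗).

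*Case 1: there is an $E$-invariant abelian ideal $\mathfrak a\supsetneq\mathfrak c$.*

For $X\in\mathfrak a$ we have $\exp(X)\ell=\ell-\ell\circ\operatorname{ad}X$. Hence $A=\exp\mathfrak a$ satisfies $A\ell=\ell+\mathfrak e_1^\perp$. Since the stabilizer of $\ell$ is $C$, it follows that $A$ is closed and that $A/C$ is a vector group.

The characters of $A$ extending $\chi$ are the $\chi_\xi=e^{i\xi}$ with $\xi|_{\mathfrak c}=\ell|_{\mathfrak c}$. By (∗), almost all of them are conjugate to $\chi_\ell$. So $\operatorname{Ind}_C^E\chi=\int^\oplus\operatorname{Ind}_A^E\chi_\xi\,d\xi$ is a multiple of $\operatorname{Ind}_{E_1}^E\operatorname{Ind}_A^{E_1}\chi_\ell$.

Consider $E'=E_1/\ker\chi_\ell$, with central circle $A/\ker\chi_\ell$ and the functional induced by $\ell|_{\mathfrak e_1}$. The orbit of this functional is conull by (∗). If $g\in E_1$ fixes it, then $g\ell\in\ell+\mathfrak e_1^\perp=A\ell$, so $g\in A$. Thus $E'$ satisfies the hypotheses, and $\dim E'<\dim E$.

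By induction, $\operatorname{Ind}_A^{E_1}\chi_\ell$ is a multiple of an irreducible representation $\sigma$. By Mackey's theorem, $\operatorname{Ind}_{E_1}^E\sigma$ is irreducible.

*Case 2: there is no such ideal.*

Every characteristic abelian ideal of the nilradical $\mathfrak n$ then lies in $\mathfrak c$. In particular, the centre of $\mathfrak n$ is $\mathfrak c$. If $\mathfrak n$ had class at least 3, the penultimate nonzero term of its lower central series would be abelian and noncentral. So either $\mathfrak n=\mathfrak c$ or $\mathfrak n$ is a Heisenberg algebra.

If $\mathfrak n=\mathfrak c$, the radical $\mathfrak r$ satisfies $[\mathfrak e,\mathfrak r]\subset\mathfrak c$, so it is nilpotent and equals $\mathfrak c$. Then $\mathfrak e=\mathfrak c\oplus\mathfrak s$ with $\mathfrak s\ne0$ semisimple. This is impossible, because every functional on $\mathfrak s$ has a nonzero stabilizer.

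Thus $\mathfrak n=\mathfrak v\oplus\mathfrak c$, where $\mathfrak v=\mathfrak n\cap\ker\ell$ is a nonzero symplectic space. Let $N=\exp\mathfrak n$, and let $E_1$ be the stabilizer of $\ell|_{\mathfrak n}$. The group $N/C$ acts simply transitively on the extensions of $\ell|_{\mathfrak c}$ to $\mathfrak n$. Hence $(x,g)\mapsto\exp(x)g$ is a diffeomorphism $\mathfrak v\times E_1\to E$. Also, $E_1$ acts symplectically on $\mathfrak v$.

Let $\sigma_0$ be the Schrödinger representation of $N$ with central character $\chi$. Realize the metaplectic group $Mp(\mathfrak v)$ by unitaries on the same space. Let $c_-\in C$ satisfy $\chi(c_-)=-1$, and put

$$E'=\big(E_1\times_{Sp(\mathfrak v)}Mp(\mathfrak v)\big)\big/\langle(c_-,-1)\rangle .$$

Then $E'/C=E_1/C$, and $E'$ has the same Lie algebra and adjoint action as $E_1$. Since $\mathfrak e=\mathfrak v\oplus\mathfrak e_1$, restriction identifies $\ell+\mathfrak n^\perp$ equivariantly with the set of extensions of $\ell|_{\mathfrak c}$ to $\mathfrak e_1$. By (∗), $E'$ satisfies the hypotheses. So $\sigma'=\operatorname{Ind}_C^{E'}\chi$ is a multiple of an irreducible representation.

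By the Stone–von Neumann theorem, $\operatorname{Ind}_C^E\chi$ is a multiple of $\operatorname{Ind}_N^E\sigma_0$. Realize the latter on functions $\xi$ on $E_1$. The substitution $\xi'(g,m)=m\,\xi(g)$ turns it into

$$ng\longmapsto\sigma_0(n)m\otimes\sigma'(g,m).$$

Since $\sigma_0$ is irreducible, this is a multiple of an irreducible representation. ∎

## 3. Construction of twists

Fix $\hbar>0$, and let $\delta$ be the modular function of $F$. Let $\mathcal L$ be the Hilbert space of functions on $\tilde F$ that satisfy $\psi(g\exp tZ)=e^{-it/\hbar}\psi(g)$ and have $|\psi|\in L^2(F)$. It carries the commuting representations

$$L_h\psi(g)=\psi(h^{-1}g),\qquad R_h\psi(g)=\delta(h)^{1/2}\psi(gh).$$

Apply Proposition 2 to $\tilde F/\exp(2\pi\hbar\mathbb Z Z)$ and the functional $\ell/\hbar$. It gives

$$\mathcal L=H\otimes K,\qquad L=\pi\otimes1,$$

where $\pi$ is irreducible and $R$ acts on $K$ alone. All of these objects depend on $\hbar$.

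Put $U=\lambda\circ\iota$ and $\mathcal W=U(F)''\subset W^*(G)$. Let $W\in\mathcal W\bar\otimes L^\infty(F)$ be the function $g\mapsto U_g$, acting on $L^2(G)\otimes\mathcal L$. Then

$$(U_h\otimes L_h)W=W(1\otimes L_h).\tag{2}$$

**Proposition 3.** There is a unitary $T\in\mathcal W\bar\otimes B(H)$ with

$$(U_h\otimes\pi_h)T=T(1\otimes\pi_h)\qquad(h\in\tilde F).\tag{3}$$

*Proof.* Put $\mathcal B=\mathcal W\bar\otimes B(H)$. By (2), there is a normal unital homomorphism $\rho:B(H)\to\mathcal B$ with $\rho(\pi_h)=U_h\otimes\pi_h$. Choose matrix units $e_{jk}$ in $B(H)$, and put

$$e=e_{11},\qquad P_0=1\otimes e,\qquad P_1=\rho(e).$$

If $y\in\mathcal B$ is a partial isometry from $P_0$ to $P_1$, then $T=\sum_k\rho(e_{k1})\,y\,(1\otimes e_{1k})$ is the required unitary.

Both projections have central support $1$, and $\mathcal B$ has separable predual. By comparison theory, it suffices to prove $\tau(P_0)=\tau(P_1)$ for every nonzero normal semifinite trace $\tau$ on $\mathcal B$, faithful or not.

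*Suppose $F$ is unimodular.* The representation $\pi$ is square integrable over $F$. Normalize Haar measure so that $\int_F\pi_ge\pi_g^*\,dg=1$. By unimodularity, also $\int_F\pi_g^*e\pi_g\,dg=1$. Put $x_g=P_1\rho(\pi_g)P_0$. Then

$$x_gx_g^*=P_1(1\otimes\pi_ge\pi_g^*)P_1,\qquad x_g^*x_g=P_0\,\rho(\pi_g^*e\pi_g)\,P_0 .$$

Integrating the identity $\tau(x_gx_g^*)=\tau(x_g^*x_g)$ gives $\tau(P_1)=\tau(P_0)$.

*Suppose $F$ is not unimodular.* We show that both traces are infinite. Now $\iota$ is a closed embedding, so $\mathcal W\cong W^*(F)$. The modular group of the Plancherel weight acts by $U_g\mapsto\delta(g)^{it}U_g$.

Cut down by the central support of $\tau$. Then $\tau$ is faithful and $\mathcal W$ is semifinite, so this modular group is implemented by a one-parameter unitary group $k_t\in\mathcal W$. Conjugation by the function $\delta^{-it}$ on $\mathcal L$ induces a flow on $B(H)$. It is implemented by a one-parameter group $d_t$ with $d_t\pi_gd_t^*=\delta(g)^{-it}\pi_g$.

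The projection $P_0$ commutes with $k_t\otimes1$. The projection $P_1$ commutes with $k_t\otimes d_t$, because every $U_g\otimes\pi_g$ does.

As $F$ has finitely many components, there is $X\in\mathfrak f$ with $\delta(\exp sX)=e^s$. Each of the groups $k_t\otimes1$ and $k_t\otimes d_t$ forms a Weyl pair with $U_{\exp sX}\otimes1$. By the Stone–von Neumann theorem, for each $j\in\{0,1\}$ we can therefore write

$$\mathcal B\cong\mathcal B_j\bar\otimes B(L^2\mathbb R),\qquad\tau=\tau_j\otimes\operatorname{Tr},\qquad0\ne P_j\in\mathcal B_j\bar\otimes L^\infty(\mathbb R).$$

For some normal positive functional $\nu\le\tau_j$, the slice $(\nu\otimes\mathrm{id})(P_j)$ is a nonzero positive multiplication operator. Such an operator has infinite trace. So $\tau(P_j)=\infty$. ∎

Let $T$ be any unitary satisfying (3). Both $(\Delta\otimes\mathrm{id})(T)$ and $T_{13}T_{23}$ intertwine $1\otimes1\otimes\pi$ with $U\otimes U\otimes\pi$. Since $\pi$ is irreducible, there is a unitary $\Omega\in\mathcal W\bar\otimes\mathcal W$ with

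$$(\Delta\otimes\mathrm{id})(T)=T_{13}T_{23}(\Omega\otimes1).\tag{4}$$

Apply $\Delta$ to the first leg of (4), and separately to the second leg. Comparing the results gives (1). So $\Omega$ is a twist. Any other choice of $T$ has the form $T(u\otimes1)$ and gives a cohomologous twist.

**Remark.** When $G=F$, the deformed function algebra $N_\Omega$ is $(B(H),\operatorname{Ad}\pi)$. To see this, use $\Delta(x)=\hat W^*(1\otimes x)\hat W$ to rewrite (4) as

$$T_{23}(\hat W\Omega^*)_{12}T_{23}^*=\hat W_{12}T_{13}.$$

By (3), the right side is the function $h\mapsto(\mathrm{id}\otimes\operatorname{Ad}\pi_h)(T)$. So $N_\Omega$ is equivariantly isomorphic to the algebra generated by the slices of $T$. If $y\in B(H)$ commutes with this algebra, then $\rho(y)=1\otimes y$. Thus $y\otimes1$ commutes with $L^\infty(F)$ and with $R$, and $y$ is scalar.

Proposition 3 used only that $L(\tilde F)''$ is a type I factor and that $F$ is unimodular or has finitely many components. For such Lie groups it therefore answers the question asked after [B1, Corollary 2.8]: every Galois object that is a type I factor comes from a twist.

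## 4. The classical limit

It remains to choose $T=T_\hbar$ so that $\Omega$ has the required expansion. Put $\epsilon=\sqrt\hbar$.

### 4.1 Localization

For $X\in\mathfrak f\subset\tilde{\mathfrak f}$ define

$$a_X\psi(g)=\epsilon\tfrac d{dt}\big|_0\psi(\exp(-tX)g),\qquad b_X\psi(g)=\epsilon\tfrac d{dt}\big|_0\psi(g\exp tX).$$

The operator $a_X=\epsilon\,dL(X)$ acts on $H$ alone. The operator $b_X$ differs from $\epsilon\,dR(X)$ by a scalar, so it acts on $K$ alone. Write $a_j=a_{X_j}$ and $b_j=b_{X_j}$. Then

$$[a_j,a_k]=i\omega_{jk}+\epsilon\,a_{[X_j,X_k]}.\tag{5}$$

Put $\theta_g=g\ell-\ell\in\mathfrak f^*$. In $\tilde{\mathfrak f}$, the element $g^{-1}$ sends $X$ to $\operatorname{Ad}_g^{-1}X+\theta_g(X)Z$, where $\operatorname{Ad}$ denotes the action on $\mathfrak f$. This gives the pointwise identity

$$i\,\theta_g(X)\,\psi(g)=\epsilon\,(a_X\psi)(g)+\epsilon\,(b_{\operatorname{Ad}_g^{-1}X}\psi)(g).\tag{6}$$

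For $y=\sum y^kX_k$ we have $\theta_{\exp y}(X_j)=\sum_k\omega_{jk}y^k+O(|y|^2)$. So the functions $\theta_j(g)=\theta_g(X_j)$ are coordinates near the identity $1\in F$.

A *word* $w$ is a product of letters $a_j$ and $b_j$, and $|w|$ is its length. Put

$$Y^j=-i\sum_kr^{kj}X_k .$$

**Lemma 4.** There are elements $D_w\in U(\mathfrak f_{\mathbb C})$, independent of $\hbar$, with $D_\emptyset=1$ and $D_{a_j}=D_{b_j}=Y^j$, that have the following property. Let $U$ be any unitary representation of $F$, let $W$ be the function $g\mapsto U_g$, and let $v$ be a smooth vector. Then for every $n$ and every smooth vector $\psi$ of $L\times R$,

$$\Big\|W(v\otimes\psi)-\sum_{|w|<n}\epsilon^{|w|}D_wv\otimes w\psi\Big\|\le C\epsilon^n\sum_{|w|=n}\|w\psi\|,$$

where $C$ is independent of $\hbar$ and $\psi$. The same holds for $W^*$ with other coefficients, those of length one being $-Y^j$. The function $\psi$ may take values in an auxiliary Hilbert space.

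*Proof.* Fix a Euclidean norm on $\mathfrak f$, and put $|X|_g^2=|X|^2+|\operatorname{Ad}_g^{-1}X|^2$.

*Step 1. Outside any neighbourhood $O$ of $1$, the norm of $\theta_g$ dual to $|\cdot|_g$ is bounded below.*

Suppose this norm is less than $c$. Then $\theta_g=\xi-\xi'\circ\operatorname{Ad}_g^{-1}$ for some $\xi,\xi'\in\mathfrak f^*$ with $|\xi|,|\xi'|<c$. Equivalently,

$$g(\ell+\xi')=\ell+\xi .$$

For small $c$ we have $\ell+\xi=h\ell$ and $\ell+\xi'=h'\ell$ with $h,h'$ close to $1$. The orbit map is injective, so $g=hh'^{-1}$. This lies in $O$ when $c$ is small enough, which proves the claim.

Normalizing the Riesz vector of $\theta_g$, we obtain a continuous map $X:F\setminus O\to\mathfrak f$ with $\theta_g(X(g))=1$ and with $|X(g)|_g$ bounded.

*Step 2. Division.*

Call a function $\phi$ from $F$ to a Hilbert space $\mathcal H$ *good* if it is bounded, Borel, and smooth near $1$. For good $\phi$, take $O$ to be a small ball in the coordinates $\theta_j$. Define $\Xi=\sum\Xi^j\otimes X_j:F\to\mathcal H\otimes\mathfrak f$ by

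$$\Xi^j=-i\int_0^1\frac{\partial\phi}{\partial\theta_j}(t\theta)\,dt\quad\text{on }O,\qquad\Xi(g)=-i\big(\phi(g)-\phi(1)\big)\otimes X(g)\quad\text{off }O .$$

Then $\phi(g)-\phi(1)=i\,\theta_g(\Xi(g))$. By Step 1, both $\Xi(g)$ and $\operatorname{Ad}_g^{-1}\Xi(g)$ are good functions of $g$. Call their components $\phi^{a_j}$ and $\phi^{b_j}$. By (6),

$$\phi\,\psi=\phi(1)\psi+\epsilon\sum_j\big(\phi^{a_j}\,a_j\psi+\phi^{b_j}\,b_j\psi\big).$$

Iterating this identity gives

$$\phi\,\psi=\sum_{|w|<n}\epsilon^{|w|}\phi^w(1)\,w\psi+\epsilon^n\sum_{|w|=n}\phi^w\,w\psi ,$$

with good functions $\phi^w$ that do not depend on $\hbar$. Each $\phi^w(1)$ is a universal linear combination of derivatives of $\phi$ at $1$.

Now take $\phi(g)=U_gv$, or $\phi(g)=U_g^{-1}v$. The first-order coefficients follow from $y^k=\sum_jr^{kj}\theta_j+O(|\theta|^2)$. ∎

### 4.2 Test vectors and expansions

Fix a nonzero even function $f\in C_c^\infty(\mathfrak f)$ supported in a small ball. Define a unit vector $\psi_\hbar\in\mathcal L$ by

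$$\psi_\hbar(\exp(\epsilon y+tZ))=c_\hbar\,e^{-it/\hbar}f(y),$$

and by zero elsewhere.

In the coordinates $\exp(x+tZ)$, the left and right invariant vector fields of $X\in\mathfrak f$ have the form $\sum c^j(x)\partial_j+c^0(x)\partial_t$, with $c^0(0)=0$. In the variable $y$, each letter therefore acts as

$$\sum c^j(\epsilon y)\,\partial_{y^j}-i\epsilon^{-1}c^0(\epsilon y).$$

This operator is smooth in $\epsilon$ through $\epsilon=0$. It changes sign under $(\epsilon,y)\mapsto(-\epsilon,-y)$. The Haar density, as a function of $\epsilon y$, is invariant under this substitution. So for every word $w$, the norm $\|w\psi_\hbar\|$ is bounded, and $\epsilon^{|w|}\langle w\psi_\hbar,\psi_\hbar\rangle$ is a smooth even function of $\epsilon$. Hence

$$\epsilon^{|w|}\langle w\psi_\hbar,\psi_\hbar\rangle\sim\sum_{2k\ge|w|}m_{w,k}\,\hbar^k.\tag{7}$$

We work on $L^2(G^3)$. For a nonempty set $I\subset\{1,2,3\}$, let $x\mapsto x_I$ be the normal representation of $\mathcal W$ in which $U_g$ acts in each leg belonging to $I$. For the rest of this section, subscripts on elements of $\mathcal W\bar\otimes B(H)$ and of $U(\mathfrak f_{\mathbb C})$ have the same meaning.

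A *test vector* is a family $v\otimes w\psi_\hbar$, where $v\in C_c^\infty(G^3)$ and $w$ is a word in the $a_j$ alone. Let $A_\hbar\in B(L^2(G^3)\otimes H)$ be a uniformly bounded family, acting trivially on $K$. We say that $A_\hbar$ *has an expansion* if there is a formal sum

$$\sum_{k\ge0,\ w}\epsilon^{2k+|w|}A_{k,w}\otimes w,\qquad A_{k,w}\in U(\mathfrak f_{\mathbb C})^{\otimes3},$$

over words in the $a_j$, whose terms of order less than $n$ reproduce $A_\hbar$ on each test vector up to $O(\epsilon^n)$, for every $n$.

We need two closure properties.

- **(E1)** Sums and products of such families have expansions. This holds because each $A_{k,w}\otimes w$ maps test vectors to test vectors, and the families are uniformly bounded.
- **(E2)** Suppose each $A_\hbar$ is normal and the expansion begins with $1$. Let $\varphi$ be a Borel function, bounded on the union of the spectra, that agrees near $1$ with a holomorphic function. Then $\varphi(A_\hbar)$ has the expansion given by the Taylor series of $\varphi$ at $1$.

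To prove (E2), note that the Taylor remainder of order $n$ is bounded by $C|t-1|^n$ on the spectra. For every test vector $\zeta$, (E1) gives $\|(A_\hbar-1)^n\zeta\|=O(\epsilon^n)$. The spectral theorem finishes the proof.

### 4.3 An approximately unitary intertwiner

Let $\nu$ be the state of $B(K)$ defined by $\psi_\hbar$. Put

$$S=(\mathrm{id}\otimes\mathrm{id}\otimes\nu)(W)\in\mathcal W\bar\otimes B(H).$$

This is a contraction, and by (2) it satisfies (3).

Let $v\otimes\eta$ be a test vector. To compute $S_I(v\otimes\eta)$, form $\eta\otimes\psi_\hbar\in(H\otimes K)\otimes(H\otimes K)$. Let $W_I$ act on $v$, the first copy of $H$ and the second copy of $K$. Then pair the second copy of $\mathcal L$ with $\psi_\hbar$. Lemma 4 applies, with the other two factors as the auxiliary space, and gives

$$S_I(v\otimes\eta)=\sum_{|w|<n}\epsilon^{|w|}\langle w''\psi_\hbar,\psi_\hbar\rangle\,(D_w)_Iv\otimes w'\eta+O(\epsilon^n).$$

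Here $w'$ and $w''$ are the $a$-part and the $b$-part of $w$. The same argument applies to $S^*$. By (7), both families have expansions:

$$S_I=1+\epsilon\sum_jY^j_I\otimes a_j+\cdots,\qquad S_I^*=1-\epsilon\sum_jY_I^j\otimes a_j+\cdots.\tag{8}$$

The dots denote terms of order at least two.

### 4.4 Making it unitary

**Lemma 5.** Let $q$ be a partial isometry in a von Neumann algebra, and let $p=q^*q$. There are unitaries $u_n$ in the algebra with $u_np\to q$ strongly.

*Proof.* Splitting by a central projection, we may assume that $p$ is finite or properly infinite. If $p$ is finite, $q$ extends to a unitary.

Otherwise write $p=\sum_{k\ge1}p_k$ with $p_k\sim p$, and put $e_n=p_1+\dots+p_n$. Then $p-e_n\sim p$, so $1-e_n\sim1$. Likewise $1-qe_nq^*\sim1$. Hence $qe_n$ extends to a unitary $u_n$, and $u_np=qe_n+u_n(p-e_n)\to q$. ∎

Let $T^0$ be a unitary given by Proposition 3. Since $\pi$ is irreducible, $S=T^0(s\otimes1)$ for a contraction $s\in\mathcal W$. Put

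$$\varphi(t)=t^{-1/2}\,1_{t\ge1/2},\qquad q=s\,\varphi(s^*s),\qquad p=q^*q=1_{[1/2,1]}(s^*s).$$

Since $(s^*s)_I\otimes1=S_I^*S_I$, property (E2) gives $\|(1-p)_Iv\|=O(\hbar^\infty)$ for all $v\in C_c^\infty(G^3)$.

By the Arzelà–Ascoli theorem, $C_c^\infty(G^3)$ lies in an increasing union of compact sets $Q_m\subset L^2(G^3)$. Bounded strong convergence is preserved by normal representations and is uniform on compact sets. So for each $\hbar$, Lemma 5 provides a unitary $u\in\mathcal W$ with

$$\|(up-q)_Iv\|\le e^{-1/\hbar}\qquad\text{for all }I\text{ and all }v\in Q_{\lceil1/\hbar\rceil}.$$

Define $T=T^0(u\otimes1)$. It is a unitary satisfying (3). Moreover,

$$T_I-S_I\,\varphi(S_I^*S_I)=T^0_I\Big(\big((up-q)+u(1-p)\big)_I\otimes1\Big),$$

and the right side is $O(\hbar^\infty)$ on test vectors. By (8), the expansion of $S_I^*S_I$ has no term of order one. So by (E1) and (E2), $T_I$ has an expansion

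$$T_I=1+\epsilon\sum_jY_I^j\otimes a_j+\cdots.\tag{9}$$

By (E2), $T_I^*=T_I^{-1}$ also has an expansion. In both cases the coefficients are the images under $x\mapsto x_I$ of elements of $U(\mathfrak f_{\mathbb C})$ that do not depend on $I$.

### 4.5 Proof of Theorem A

Let $\Omega_\hbar$ be the twist that (4) defines for this $T$. For disjoint $I$ and $J$, equation (4) reads

$$(\Omega_\hbar)_{I,J}\otimes1=T_J^*\,T_I^*\,T_{I\cup J}.$$

The right side has an expansion. Apply it to $v\otimes\psi_\hbar$, pair with $\psi_\hbar$, and use (7). We obtain

$$(\Omega_\hbar)_{I,J}\,v\sim\sum_k\hbar^k\,\Omega^{(k)}_{I,J}\,v,$$

where $\Omega^{(0)}=1$ and the elements $\Omega^{(k)}\in U(\mathfrak f_{\mathbb C})^{\otimes2}$ do not depend on $I$ or $J$.

The case $I=\{1\}$, $J=\{2\}$ is the required estimate. The other cases show that (1) passes to the formal series, because $U(\mathfrak g_{\mathbb C})^{\otimes3}$ acts faithfully on $C_c^\infty(G^3)$.

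It remains to identify the first-order term. We have

$$\big((\Omega_\hbar)_{21}\Omega_\hbar^*-1\big)\otimes1=T_1^*T_2^*\,[T_1,T_2].$$

By (9) and (5), on test vectors this equals

$$i\hbar\sum_{j,k}\omega_{jk}\,Y^j\otimes Y^k+O(\epsilon^3).$$

Finally,

$$\sum_{j,k}\omega_{jk}\,Y^j\otimes Y^k=-\sum r^{lj}\omega_{jk}r^{mk}\,X_l\otimes X_m=-\sum r^{ml}X_l\otimes X_m=r .$$

Hence $\Omega^{(1)}_{21}-\Omega^{(1)}=ir$. ∎

## 5. The Poincaré group: proof of Theorem B

The unimodular case is Theorem A(1). Assume that $\mathfrak f$ is not unimodular. We find an admissible closed subgroup, without using the classification in [Z].

The non-solvable subalgebras of $\mathfrak{so}(1,3)$ are conjugate to $\mathfrak{so}(3)$, $\mathfrak{so}(1,2)$ or $\mathfrak{so}(1,3)$, and these have no nonzero characters. The character $\operatorname{tr}\operatorname{ad}$ of $\mathfrak f$ vanishes on translations, so it factors through the Lorentz projection of $\mathfrak f$. This projection is therefore solvable. After conjugation,

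$$\mathfrak f\subset\mathfrak q=\mathfrak b\ltimes\mathbb R^4,\qquad\mathfrak b=\mathbb Rk\oplus\mathbb Rj\oplus\mathfrak n .$$

Here $k$ is a boost, $j$ is the rotation commuting with it, and $\mathfrak n$ consists of null rotations.

Write $\mathbb R^4=\mathbb Re_+\oplus V_\perp\oplus\mathbb Re_-$, and put $\mathfrak u=\mathfrak n\ltimes\mathbb R^4$. The eigenspaces of $\operatorname{ad}k$ are

$$\mathfrak q_{-1}=\mathbb Re_-,\qquad\mathfrak q_0=\mathbb Rk\oplus\mathbb Rj\oplus V_\perp,\qquad\mathfrak q_1=\mathfrak n\oplus\mathbb Re_+ .$$

Elements of $\mathbb Rj+\mathfrak u$ have purely imaginary adjoint spectrum. So $\mathfrak f$ contains some $h\in k+\mathbb Rj+\mathfrak u$. Conjugating by a null rotation and a translation, we may assume $h\in\mathfrak q_0$.

The grading above is then the grading by real parts of the eigenvalues of $\operatorname{ad}h$. Hence $\mathfrak f$ is graded. The same construction grades $\tilde{\mathfrak f}$, with $Z$ in degree $0$.

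**Case 1: $\mathfrak f=\mathbb Rh\oplus(\mathfrak f\cap\mathfrak u)$.** Non-unimodularity means that $\dim\mathfrak f_1\ne\dim\mathfrak f_{-1}$. We claim that $\operatorname{ad}\tilde{\mathfrak f}$ has a common eigenvector $\Lambda\in\tilde{\mathfrak f}_{\mathbb C}$ of degree $\pm1$.

If one of $\tilde{\mathfrak f}_{\pm1}$ vanishes, the other is a nonzero ideal, and Lie's theorem gives $\Lambda$.

Otherwise $e_-\in\mathfrak f$ and $\dim\mathfrak f_1\ge2$. So some $n\in\mathfrak f_1$ has a nonzero $\mathfrak n$-component. Put $x=[n,e_-]\in V_\perp$. Then $[n,x]=ce_+$ with $c\ne0$. The cocycle identity for $n,x,e_-$ gives $\omega(e_+,e_-)=0$. Hence the degree-one lift $\Lambda$ of $e_+$ spans an ideal of $\tilde{\mathfrak f}$. This proves the claim.

View $\Lambda$ as a nonconstant affine function on $\mathcal A$. Both $\Lambda$ and $\operatorname{Pf}$ are relative invariants. Their infinitesimal characters are nonzero and vanish on the hyperplane $\mathfrak f\cap\mathfrak u$, so they are proportional. Therefore

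$$\Lambda\,d\operatorname{Pf}=m\operatorname{Pf}\,d\Lambda$$

for some constant $m\ne0$. This holds on the open orbit, hence everywhere. It follows that $m$ is a positive integer and that $\operatorname{Pf}$ is a constant multiple of $\Lambda^m$. Since $\operatorname{Pf}$ is real, we may take $\Lambda$ real.

The set $\{\operatorname{Pf}\ne0\}$ thus consists of two half-spaces. They are simply connected, so the simply connected group $F_0$ with Lie algebra $\mathfrak f$ acts simply transitively on each.

Let $\sigma\in SO(1,3)$ act as $-1$ on $e_\pm$ and as $+1$ on $V_\perp$. It acts on $\mathfrak f$ by $(-1)^{\deg}$. The same formula defines an automorphism of $\tilde{\mathfrak f}$ that fixes $Z$ and sends $\Lambda$ to $-\Lambda$. This automorphism exchanges the two half-spaces. So $F=F_0\rtimes\langle\sigma\rangle$ is admissible.

Finally, $F$ embeds as a closed subgroup of $SO(1,3)\ltimes\mathbb R^4$. Indeed, $\exp(\mathfrak f\cap\mathfrak u)$ is closed and simply connected in the unipotent group $\exp\mathfrak u$, the element $\exp th$ has boost parameter $t$, and $\sigma$ lies outside the identity component.

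**Case 2: $\mathfrak f$ maps onto $\mathfrak q/\mathfrak u$.** Then $\mathfrak f$ contains $j+x$ and $k+y$ for some $x,y\in V_\perp$. Conjugation by a translation in $V_\perp$ makes $x=0$. Then $[j,[j,k+y]]=-y$, so $k\in\mathfrak f$.

Thus $\mathfrak f$ is the sum of $\mathbb Rk\oplus\mathbb Rj$ and some of its pairwise inequivalent irreducible modules $\mathfrak n$, $V_\perp$, $\mathbb Re_+$ and $\mathbb Re_-$. Since $\dim\mathfrak f$ is even, $\mathfrak f$ contains both of $e_\pm$ or neither. Since $\mathfrak f$ is not unimodular, it contains $\mathfrak n$. Closure under brackets leaves only $\mathfrak f=\mathfrak q$ and $\mathfrak f=\mathfrak b$.

Suppose $\mathfrak f=\mathfrak q$. By the cocycle identity, $\omega|_{\mathbb R^4}$ is $\mathfrak b$-invariant. It vanishes, because $\mathfrak b$ has trivial centralizer in $\mathfrak{so}(1,3)\cong\Lambda^2(\mathbb R^4)^*$. No weight of $(k,j)$ on $\mathbb R^4$ is zero or opposite to a weight on $\mathfrak n$. So the weight-space lift of $\mathbb R^4$ is an abelian ideal of $\tilde{\mathfrak f}$. The Lorentz square of the momentum is then a nonconstant invariant function on $\mathcal A$. This contradicts the openness of the orbit of $\ell$.

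So $\mathfrak f=\mathfrak b$. Outside the excepted case, $\omega=\xi([\cdot,\cdot])$ for some $\xi\in\mathfrak b^*$, and $\xi|_{\mathfrak n}\ne0$. The closed subgroup $\mathbb C^*\ltimes\mathbb C\subset PSL(2,\mathbb C)$ acts simply transitively on $\{\xi'\in\mathfrak b^*:\xi'|_{\mathfrak n}\ne0\}$. It is therefore admissible, with the split central extension.

In both cases Theorem A(2) applies. ∎

## 6. Quantum Minkowski space: proof of Theorem C

Let $M=\mathbb R^4$ and $N=N_\Omega$. Following the usual cotensor product construction of Hopf–Galois theory, define

$$\mathcal M_\Omega=\{x\in L^\infty(M)\bar\otimes N:\ x(gp)=\beta_g(x(p))\text{ for }g\in G\text{ and almost all }p\}.$$

By (G3), $\gamma$ acts on the values of these functions. A fixed point is a $G$-invariant scalar function, hence a constant. So the action is ergodic.

**The weight.** For $x\ge0$, the integral $\int_Mx(p)\,dp$ is a $\beta$-invariant element of the extended positive cone of $N$. It is therefore a scalar $\mu(x)\in[0,\infty]$. Equivalently,

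$$\mu(x)=\int_M\nu(x(p))\,dp\qquad\text{for every normal state }\nu\text{ of }N.$$

So $\mu$ is a normal faithful weight. Let $\nu'$ be a normal state of $L^\infty(G_\Omega)$. Replacing $\nu$ by the state $(\nu'\otimes\nu)\gamma$ gives $\mu((\nu'\otimes\mathrm{id})\gamma(x))=\mu(x)$. Thus $\mu$ is invariant.

By (G1), there is $a\in N_+$ with $\int_G\beta_g(a)\,dg=1$. For $f\in L^\infty(M)$ put

$$\hat f(p)=\int_Gf(g^{-1}p)\,\beta_g(a)\,dg .$$

The map $f\mapsto\hat f$ is a normal unital positive map into $\mathcal M_\Omega$, and $\mu(\hat f)=\int f$ for $f\ge0$. Letting integrable functions $f$ increase to $1$ shows that $\mu$ is semifinite.

**The wave operator.** Let $U$ now denote the representation of $G$ on $L^2(M)$. Let $\mathcal X$ be the space of bounded operators $\xi:L^2G\to L^2M\otimes L^2G$ with

$$\xi y=(1\otimes y)\xi\quad(y\in N'),\qquad\xi V_g=(U_g\otimes V_g)\xi\quad(g\in G).$$

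For $\xi,\xi'\in\mathcal X$, the operator $\xi^*\xi'$ lies in $N^\beta=\mathbb C$. This makes $\mathcal X$ a Hilbert space, with $\|\xi\|=\|\xi\kappa\|$ for every unit vector $\kappa$. The formula $(\xi_x\kappa)(p)=x(p)\kappa$ embeds $L^2(\mathcal M_\Omega,\mu)$ isometrically in $\mathcal X$.

We show that this embedding is onto. Take an orthonormal basis $(f_n)$ of $L^2M$ consisting of bounded functions, and put

$$\Theta_n=\int_G|U_gf_n\rangle\langle U_gf_n|\otimes\beta_g(a)\,dg .$$

These positive operators preserve $\mathcal X$ and sum strongly to $1$. So $\xi=\sum_n\Theta_n\xi$ for every $\xi\in\mathcal X$. Moreover $\Theta_n\xi=\xi_x$, where

$$x(p)=\Big(\int_Gf_n(g^{-1}p)\,\langle U_gf_n|\otimes\beta_g(a)\,dg\Big)\xi .$$

Integration against $\beta_g(a)\,dg$ is completely contractive, so $\|x(p)\|\le\|f_n\|_\infty\|\xi\|$. Hence $x\in\mathcal M_\Omega$, and $\mathcal X=L^2(\mathcal M_\Omega,\mu)$.

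The operators $e^{it\Box}$ commute with $U$. So $\xi\mapsto(e^{it\Box}\otimes1)\xi$ is a strongly continuous unitary group on $\mathcal X$. Its self-adjoint generator is $\Box$ applied to $N$-valued functions. The group acts on the $L^2M$ leg, while $\gamma$ acts on the $N$ leg, so they commute.

**Solutions.** Let $f\ne0$ be bounded, with $(\Box+m^2)f=0$. Then $(\Box+m^2)\hat f=0$ in the sense of distributions.

Suppose that $\hat f=0$ for every choice of $a$. Pair with a test function on $M$. This gives a bounded function $\phi$ on $G$, nonzero for a suitable test function, such that $\int\phi(g)\beta_g(a)\,dg=0$ for all integrable $a\ge0$. Polarization and the totality statement in (G1) force $\phi=0$, a contradiction. ∎

## 7. The connected $ax+b$ group: proof of Theorem D

Let $G=\mathbb R_+\ltimes A$ with $A=\mathbb R$, and let $N=N_\Omega$. Put $\mathcal B_0=N\rtimes A$. By (G1),

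$$\mathcal B=N\rtimes G=\mathcal B_0\rtimes\mathbb R_+$$

is a type I factor. Write $u_s$ for $s\in\mathbb R_+$ and $u_b$ for $b\in A$ for the canonical unitaries.

**Step 1: the centre of $\mathcal B_0$.** The dual action $u_s\mapsto s^{it}u_s$ on $\mathcal B$ is implemented by a one-parameter group $w_t$. Its fixed-point algebra is $\mathcal B_0$. So $\mathcal B_0=\{w_t\}'\cap\mathcal B$ is of type I, with centre $\mathcal C=\{w_t\}''$. By the Stone–von Neumann theorem, $\mathcal C\cong L^\infty(\mathbb R_+)$, and $\operatorname{Ad}u_s$ acts on it by translation.

**Step 2: the dual action $\hat\beta$ of $\hat A$ is trivial on $\mathcal C$.** The automorphisms $\operatorname{Ad}u_s$ and $\hat\beta_p$ of $\mathcal B_0$ define an action of $G'=\mathbb R_+\ltimes\hat A$ on $\mathcal C$. The group $G'$ is again the connected $ax+b$ group.

Take a point realization of this action, by Mackey's theorem. The subgroup $\mathbb R_+$ has a free conull orbit. So the space is $G'/Q$ up to a null set, for a closed one-dimensional subgroup $Q$.

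The identity component of $Q$ is either $\hat A$ or a conjugate of $\mathbb R_+$. In the second case it is its own normalizer, so $G'/Q$ is the affine line. There $\mathbb R_+$ has two open orbits, which is impossible. Hence $\hat A\subset Q$. Since $\hat A$ is normal, it acts trivially.

It follows that $\mathcal C\subset\mathcal B_0^{\hat\beta}=N$, and so $\mathcal C$ is central in $N$.

**Step 3: $N$ is commutative.** An automorphism of a type I algebra that fixes the centre is inner. A continuous one-parameter group of inner automorphisms of an algebra with separable predual is implemented by a one-parameter unitary group in the algebra [K]. So $\hat\beta_p=\operatorname{Ad}v_p$ with $v_p\in\mathcal B_0$.

The $v_p$ are fixed by $\hat\beta$ and commute with its fixed points. Hence they lie in the centre of $N$. They satisfy $\beta_b(v_p)=e^{-ipb}v_p$.

We now use Landstad's theorem [T]. It says that if an action of $\mathbb R$ has a continuous one-parameter group of unitary eigenoperators indexed by the dual group, then these unitaries and the fixed points generate the algebra. Applied to $A$, it shows that $N$ is generated by $N^A$ and the $v_p$. Applied to $\mathbb R_+$ acting on $N^A$, it shows that $N^A$ is generated by $N^G=\mathbb C$ and the $w_t$.

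Therefore $N$ is commutative, and $N\cong\mathcal C\bar\otimes L^\infty(\mathbb R)$. The group $A$ translates the second variable, and $\mathbb R_+$ acts on $\mathcal C$ by translation. So $G$ acts essentially freely and transitively, and $N\cong L^\infty(G)$.

By (G2), $\Omega$ is a coboundary. In particular $\Omega_{21}=\Omega$, which excludes every classical limit $r\ne0$. ∎
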